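\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{The Baum--Connes conjecture for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

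\begin{document}

\begin{abstract}
For a group $\Gamma$ acting properly and cocompactly by isometries on a proper CAT(0) space, we show that $\Gamma$ and all of its subgroups satisfy the Baum--Connes conjecture. No further assumption is made on the space. It may for example be the universal cover of any closed manifold of nonpositive curvature. The main step is the estimate $\|\lambda(f)\|\leq \exp(Cr/\log r)\|f\|_2$ for functions $f$ supported in the ball of radius $r$ in $\Gamma$.

For these groups, this removes the rapid decay hypothesis from a theorem of Lafforgue and adds surjectivity to the injectivity theorem of Kasparov and Skandalis. It also gives the Kadison--Kaplansky conjecture for all torsion-free CAT(0) groups.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the reduced $C^*$-algebras of CAT(0) groups, that is, of groups acting properly and cocompactly by isometries on a proper CAT(0) space. The class contains the fundamental groups of closed nonpositively curved manifolds, Coxeter groups, and cocompact lattices on symmetric spaces and on buildings \cite{BH,Davis}. Many of its members have property (T). The algebraic $K$- and $L$-theory of their group rings is described by the Farrell--Jones conjecture, which Bartels--L\"uck \cite{BL} and Wegner \cite{Wegner} proved for the whole class.

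The analytic counterpart is the Baum--Connes conjecture \cite{BCH}. For a countable group $\Gamma$ it asserts that the assembly map
\[
\mu_r:K_*^{\Gamma}(\underline{E}\Gamma)\to K_*(C_r^*(\Gamma))
\]
is an isomorphism. Counterexamples among general finitely generated groups have recently been announced \cite{OpenAI}, see also \cite{AFS}. For CAT(0) groups the map $\mu_r$ is injective, by Kasparov \cite{Kasparov} in the Riemannian case and by Kasparov--Skandalis \cite{KS} in general. Surjectivity has been established under additional hypotheses, such as the Haagerup property \cite{HK} or hyperbolicity \cite{Lafforgue,MY}. We refer to \cite{GJV} for a survey.

Lafforgue \cite{Lafforgue} proved that a CAT(0) group satisfies the conjecture as soon as it has the rapid decay property (RD). This property originates in work of Haagerup \cite{Haagerup} and Jolissaint \cite{Jolissaint}. It asks for a polynomial $Q$ such that $\|\lambda(f)\|\leq Q(r)\|f\|_2$ whenever $f$ is supported in the ball of radius $r$. It holds for cocompact groups on CAT(0) cube complexes \cite{CR} and on $\widetilde{A}_2$-buildings \cite{RRS,LafforgueRD,BN}, and for cocompact lattices in products of Lie groups of rank one or of type $A_2$ \cite{LafforgueRD,ChatterjiLattices}. These proofs use a detailed description of the geometry at hand. Whether all CAT(0) groups have RD is an open problem listed in \cite{ChatterjiSurvey}.

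We prove the Baum--Connes conjecture for all CAT(0) groups without deciding that problem. Our main result is as follows.

\begin{thmx}\label{thm:A}
Let $\Gamma$ be a subgroup of a CAT(0) group. Then the assembly map $\mu_r:K_*^{\Gamma}(\underline{E}\Gamma)\to K_*(C_r^*(\Gamma))$ is an isomorphism. If $\Gamma$ is torsion-free, then $0$ and $1$ are the only idempotents in $C_r^*(\Gamma)$.
\end{thmx}

The role of RD is taken over by the following estimate, which occupies most of the paper.

\begin{thmx}\label{thm:B}
Let $\Gamma$ be a CAT(0) group with a word length. There is a constant $C$ such that for all $r\geq 2$ and all $f\in\CC\Gamma$ supported in the ball of radius $r$,
\[
\|\lambda(f)\|\leq \exp\Big(\frac{Cr}{\log r}\Big)\|f\|_2 .
\]
\end{thmx}

Part of our argument resembles the way Borst \cite[Sections 3 and 5]{Borst} treats words of length $d$ in a graph product, which builds on \cite{Haagerup,RX,CKL}. There an operator is written as a sum over the places at which a word can be split. The part belonging to one type of splitting is a matrix, with rows and columns indexed by the two ends of the word. The number of types is polynomial in $d$, and this loss is finally absorbed by an exponential factor. A similar pattern appears here for CAT(0) groups, with paths in place of words.

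In Section \ref{sec:splitting} we attach to every path a set of \emph{splitting points} of polynomial size. The paths that split near a fixed point form a Hilbert--Schmidt matrix whose norm is controlled by an $\ell^2$-norm. The new difficulty is that there is no normal form, so nothing guarantees that this matrix accounts for a noticeable part of the operator. Section \ref{sec:chains} resolves this. We show that a reversible Markov chain with spectral gap of order $1/m^2$ splits near one fixed point within $O(m)$ steps, with probability at least $e^{-O(m)}$. It is essential that this time is the square root of the relaxation time. In Section \ref{sec:decay} we extract such a chain from a convolution operator and obtain an inequality between the $\ell^2$-norms of its powers, which we integrate to get Theorem \ref{thm:B}. In Section \ref{sec:BC} the subexponential loss disappears in the spectral radius formula, and Theorem \ref{thm:A} follows from Lafforgue's theorem on unconditional completions. The known techniques that enter are credited where they are used.

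Both theorems are proved for a larger class of actions, which need not be cocompact (Definition \ref{def:admissible}). They require no smooth, polyhedral or algebraic structure on the space. They apply for instance to the fundamental group of any complete manifold with bounded nonpositive curvature and positive injectivity radius, and to cocompact lattices on buildings of any Coxeter type (Corollary \ref{cor:examples}). We do not obtain the polynomial bound of RD, and we make no claim about the conjecture with coefficients.

\section{Preliminaries}

Our references are \cite{BH} for CAT(0) spaces and \cite{Valette} for the Baum--Connes conjecture. In this section we fix notation, introduce the actions that we work with, and state the theorem of Lafforgue that is needed in Section \ref{sec:BC}.

\subsection*{CAT(0) spaces}
Throughout, $(X,d)$ is a complete CAT(0) space with a base point $o$. We write $B(p,R)$ for a closed ball and $\overline{\conv}(Y)$ for a closed convex hull. Besides comparison with Euclidean triangles, we use the following facts, see \cite[Chapter II.2]{BH} and \cite[Sections 4 and 6]{Sturm}.
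\begin{enumerate}[(C1)]
\item If $\sigma,\sigma':[0,1]\to X$ are geodesics of constant speed, then $t\mapsto d(\sigma(t),\sigma'(t))$ is convex. In particular, balls are convex.
\item If $F\subseteq X$ is nonempty, closed and convex, then each $p\in X$ has a unique nearest point $p'\in F$, and $d(p',y)\leq d(p,y)$ for all $y\in F$.
\item Let $(u_i)$ be finitely many points and let $\chi=(\chi_i)$ be a probability vector. The function $\sum_i\chi_i d(\cdot,u_i)^2$ has a unique minimizer $b$, called the barycentre. It lies in $\overline{\conv}\{u_i\}$, depends continuously on $\chi$, and satisfies
\begin{align}\label{eq:variance}
\sum_i\chi_i d(y,u_i)^2\geq d(y,b)^2+\sum_i\chi_i d(b,u_i)^2\qquad (y\in X).
\end{align}
\end{enumerate}

\subsection*{Admissible actions}

\begin{definition}\label{def:admissible}
An isometric action of a discrete group $\Gamma$ on $X$ is \emph{admissible} if the following hold.
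\begin{enumerate}
\item For all $r,s>0$ there is an integer $N(r,s)$ such that every ball of radius $r$ is covered by $N(r,s)$ sets of diameter at most $s$.
\item For all $r>0$ there is an integer $D(r)$ such that $\#\{g\in\Gamma: d(gz,z')\leq r\}\leq D(r)$ for all $z,z'\in X$.
\end{enumerate}
\end{definition}

A proper cocompact action on a proper space is admissible, since all the points involved can be translated into one compact set. The restriction of an admissible action to a subgroup is admissible. We put
\[
\Gamma_r=\{g\in\Gamma: d(o,go)\leq r\}.
\]
These sets are symmetric and satisfy $\Gamma_r\Gamma_s\subseteq\Gamma_{r+s}$.

\begin{lemma}\label{lem:growth}
For an admissible action there is $h>0$ such that $\#\Gamma_r\leq e^{hr}$ for all $r\geq 1$.
\end{lemma}
\begin{proof}
Suppose that $B(o,k)$ is covered by nonempty sets of diameter at most $1$, and choose a point in each. As $X$ is geodesic, the balls of radius $2$ around these points cover $B(o,k+1)$. By induction, $B(o,k)$ is covered by $N(2,1)^k$ sets of diameter at most $1$. Hence $\#\Gamma_k\leq D(1)N(2,1)^k$.
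\end{proof}

\subsection*{Convolution operators}
For $f\in\CC\Gamma$, let $\lambda(f)$ be left convolution by $f$ on $\ell^2(\Gamma)$. If $|f|\leq f'$ pointwise, then $\|\lambda(f)\|\leq\|\lambda(f')\|$. By a \emph{weight} we mean a nonzero finitely supported function $a:\Gamma\to[0,\infty)$ with $a(g^{-1})=a(g)$. Its convolution powers are written $a^t$, with $a^0=1_{\{e\}}$, and they are again weights.

To a weight $a$ we associate the symmetric matrix $A(x,y)=a(x^{-1}y)$, where $x,y\in\Gamma$. Inversion in $\Gamma$ makes $A$ unitarily equivalent to $\lambda(a)$, and $A^t1_{\{e\}}=a^t$. For a finite set $S\subseteq\Gamma$ we write $A_S$ for the compression of $A$ to $\ell^2(S)$, and we put
\[
\rho_a(S)=\|A_S\|.
\]
Since the canonical trace on $C_r^*(\Gamma)$ is faithful, the spectral theorem gives
\begin{align}\label{eq:limit}
\lim_{t\to\infty}\|a^t\|_2^{1/t}=\|\lambda(a)\|.
\end{align}

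\subsection*{Unconditional completions}
An \emph{unconditional completion} of $\CC\Gamma$ is its completion $\calA(\Gamma)$ in an algebra norm for which $|f|\leq|f'|$ implies $\|f\|\leq\|f'\|$. Lafforgue constructs an assembly map $\mu_{\calA}:K_*^{\Gamma}(\underline{E}\Gamma)\to K_*(\calA(\Gamma))$. If the identity of $\CC\Gamma$ extends to a continuous map $\theta:\calA(\Gamma)\to C_r^*(\Gamma)$, then $\mu_r=\theta_*\circ\mu_{\calA}$, see \cite[Section 1.7]{Lafforgue}.

\begin{theorem}[{\cite[Th\'eor\`eme 0.0.2]{Lafforgue}}]\label{thm:lafforgue}
Suppose that $\Gamma$ acts properly and isometrically on a metric space $X_0$ that is uniformly locally finite, weakly geodesic and strongly bolic. Then $\mu_{\calA}$ is an isomorphism for every unconditional completion $\calA(\Gamma)$.
\end{theorem}

Here uniformly locally finite means that balls of any given radius have bounded cardinality. The other two hypotheses hold if there is $\kappa\geq0$ for which the following are true, see \cite{KS,MY}.
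\begin{enumerate}[(B1)]
\item For all $x,y\in X_0$ and $0\leq t\leq d(x,y)$ there is $z\in X_0$ with $d(x,z)\leq t+\kappa$ and $d(z,y)\leq d(x,y)-t+\kappa$.
\item For all $x,y\in X_0$ there is $w\in X_0$ such that for all $z\in X_0$,
\[
2d(w,z)\leq\big(2d(x,z)^2+2d(y,z)^2-d(x,y)^2\big)^{1/2}+4\kappa .
\]
\item For all $r,\eta>0$ there is $R>0$ such that $d(x,x')+d(y,y')\leq r$ and $d(x,y)+d(x',y')\geq R$ imply
\[
d(x,y')+d(x',y)\leq d(x,y)+d(x',y')+\eta .
\]
\end{enumerate}

\section{Polynomial growth of sets of splitting points}\label{sec:splitting}

From now on we fix an admissible action of $\Gamma$ on $X$, together with the constants
\begin{align}\label{eq:constants}
n_0=N(2,1),\qquad \eps=\frac{1}{50n_0},\qquad n=N(1,\eps).
\end{align}
In this section we define the splitting points of a finite subset of $X$ and bound their number. We then prove two facts about directions that will let us locate such points.

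\subsection{The maps $E_R$}

\begin{definition}
Let $R\geq1$ and let $Y\subseteq X$ be finite and nonempty. For $y_1,\ldots,y_n\in Y$, with repetitions allowed, and $r_1,\ldots,r_n\in\eps\ZZ\cap[0,2R+\eps]$, consider the closed convex set
\begin{align}\label{eq:cell}
\overline{\conv}\{y_1,\ldots,y_n\}\cap\bigcap_{i=1}^nB(y_i,r_i).
\end{align}
When it is nonempty, take its point nearest to $y_1$. Let $E_R(Y)$ be the set of all points obtained in this way. The set of \emph{splitting points} of $Y$ is the $n$-th iterate
\[
\Spl_R(Y)=E_R^{\,n}(Y).
\]
\end{definition}

For example, if $Y$ consists of two points at distance at most $2R$, then $E_R(Y)$ is a finite $\eps$-dense subset of the segment between them. In the tree of a free group this corresponds to the places at which a reduced word can be split.

\begin{lemma}\label{lem:splitting}
Let $R\geq1$ and let $Y\subseteq X$ be finite and nonempty.
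\begin{enumerate}[(i)]
\item We have $Y\subseteq E_R(Y)\subseteq\overline{\conv}(Y)$. The map $E_R$ preserves inclusions and commutes with the action of $\Gamma$.
\item Let $Y'\subseteq Y$ have at most $n$ elements, and let $p\in X$ satisfy $d(p,y)\leq2R$ for all $y\in Y'$. Then there is $z\in E_R(Y)$ with $d(z,y)\leq d(p,y)+\eps$ for all $y\in Y'$.
\item We have $\#\Spl_R(Y)\leq(3R\,\#Y/\eps)^{\alpha}$, where $\alpha=(n+1)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Taking all $y_i$ equal to $y$ produces the point $y$. The other claims are immediate from the definition.

(ii) We may assume that $Y'$ is nonempty. List its elements as $y_1,\ldots,y_n$ and put $r_i=\eps\lceil d(p,y_i)/\eps\rceil$. By (C2), the point of $\overline{\conv}(Y')$ nearest to $p$ lies in the set \eqref{eq:cell}. So this set is nonempty, and it contains a point $z\in E_R(Y)$.

(iii) Put $Q=3R/\eps$. There are at most $Q$ choices for each $r_i$, so $\#E_R(Y)\leq(Q\,\#Y)^n$. Hence $Q\,\#E_R(Y)\leq(Q\,\#Y)^{n+1}$, and we iterate this $n$ times.
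\end{proof}

\subsection{The maps $\dir_p$}
For $d(p,z)\geq1$, let $\dir_p(z)$ be the point of the segment $[p,z]$ at distance $1$ from $p$. The first fact says that the conclusion of Lemma \ref{lem:splitting}(ii) forces an angle that is at most slightly obtuse.

\begin{lemma}\label{lem:angle}
Let $p,q,z,z'\in X$ satisfy $d(p,q)\leq4\eps$, $d(p,z)\geq2$, $d(q,z')\geq2$ and $d(z,z')\leq d(p,z')+\eps$. Then
\[
d(\dir_p(z),\dir_q(z'))\leq\sqrt2+9\eps .
\]
\end{lemma}
\begin{proof}
Put $s=d(p,z)$, $t=d(p,z')$ and $t'=d(q,z')$, and note that $t\geq1$. The comparison angle $\vartheta$ at $p$ of the triangle $(p,z,z')$ satisfies
\[
\cos\vartheta\geq\frac{s^2+t^2-(t+\eps)^2}{2st}=\frac{s^2-\eps^2}{2st}-\frac{\eps}{s}\geq-\eps .
\]
By comparison, $d(\dir_p(z),\dir_p(z'))\leq\sqrt{2+2\eps}\leq\sqrt2+\eps$.

Let $y$ be the point of $[q,z']$ at distance $t'/t$ from $q$. By (C1) we have $d(\dir_p(z'),y)\leq d(p,q)$. Moreover $d(y,\dir_q(z'))=|t'-t|/t\leq d(p,q)$. Adding the three estimates proves the lemma.
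\end{proof}

The second fact says that a field of directions pointing into a ball must make a definitely obtuse angle somewhere. The gain over $\sqrt2$ is of the same nature as in Jung's inequality for finite-dimensional CAT(0) spaces \cite{CL}.

\begin{proposition}\label{prop:field}
Let $B\subseteq X$ be a closed ball, and let $V\subseteq B$ be a finite set such that every point of $B$ is within distance $\eps$ of $V$. For each $p\in V$ let $u_p\in B$ be a point with $d(p,u_p)=1$. Then there are $p,q\in V$ with
\[
d(p,q)\leq4\eps\qquad\text{and}\qquad d(u_p,u_q)>\sqrt2+10\eps .
\]
\end{proposition}
\begin{proof}
For $y\in B$, let $\phi(y)$ be the probability vector on $V$ proportional to $p\mapsto\max\{0,2\eps-d(y,p)\}$. For a probability vector $\chi$ on $V$, let $b(\chi)\in B$ be the barycentre of the points $u_p$ with weights $\chi_p$. Both maps are continuous. By Brouwer's theorem there is $\chi$ with $\phi(b(\chi))=\chi$. Put $b=b(\chi)$ and let $V'$ be the support of $\chi$.

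For $p\in V'$ we have $d(p,b)<2\eps$, and so $1-2\eps\leq d(u_p,b)\leq2$. By \eqref{eq:variance}, every $q\in V'$ satisfies
\begin{align}\label{eq:lower}
\sum_{p}\chi_p\,d(u_q,u_p)^2\geq2(1-2\eps)^2\geq2-8\eps .
\end{align}
The ball $B(b,2)$ is covered by $n_0$ sets of diameter at most $1$. We can therefore choose $q\in V'$ such that the points $p$ with $d(u_q,u_p)\leq1$ have total weight at least $1/n_0=50\eps$.

Any two points of $V'$ are within distance $4\eps$. If the conclusion were false, we would have $d(u_q,u_p)^2\leq(\sqrt2+10\eps)^2\leq2+31\eps$ for all $p\in V'$. The left-hand side of \eqref{eq:lower} would then be at most $2+31\eps-50\eps$, which is a contradiction.
\end{proof}

\section{Splitting points of reversible Markov chains}\label{sec:chains}

In this section $P$ is a stochastic matrix on a finite set $S$, reversible with respect to a strictly positive probability measure $\nu$. We let $m\geq1$ be an integer and assume that
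\begin{align}\label{eq:gap}
\text{all eigenvalues of $P$ on $L^2(\nu)\ominus\CC1$ are at most } 1-\frac{1}{2m^2}.
\end{align}
We also fix $R\geq1$, the ball $B=B(o,R)$, and an arbitrary map $\iota:S\to B$. Let $(x_t)_{t\geq0}$ be the stationary Markov chain with matrix $P$ and marginal $\nu$, and put
\[
Y_t=\{\iota(x_0),\ldots,\iota(x_t)\}.
\]
The goal is Theorem \ref{thm:selection}, which finds a deterministic point that is close to $\Spl_R(Y_t)$ with not too small a probability, for a time $t$ of order $m$.

\subsection{Large families}
Chebyshev polynomials are a classical means of bounding the distance between two sets by the square root of the relaxation time, see for instance \cite{CGY}. We need a version that keeps track of the probability.

\begin{lemma}\label{lem:chebyshev}
Let $K\geq1$ be an integer and let $W,W'\subseteq S$ have measure at least $1/K$. Then there is $0\leq s\leq2Km$ with $\PP(x_0\in W,\,x_s\in W')\geq e^{-3Km}$.
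\end{lemma}
\begin{proof}
Put $\gamma=1/(2m^2)$. Define polynomials by $q_0=1$, $q_1(y)=y+\gamma$ and
\[
q_{k+1}(y)=2(y+\gamma)q_k(y)-q_{k-1}(y).
\]
Thus $q_k(y)$ is the $k$-th Chebyshev polynomial evaluated at $y+\gamma$. In particular $|q_k|\leq1$ on $[-1,1-\gamma]$ and $q_k(1)\geq1+k^2\gamma$. Since $\gamma\leq1/2$, the recursion shows that the absolute values of the coefficients of $q_k$ have sum at most $4^k$.

Take $k=2Km$, so that $q_k(1)\geq2K^2$. By \eqref{eq:gap} the operator $q_k(P)$ is a contraction on $L^2(\nu)\ominus\CC1$. Hence
\[
\langle 1_W,q_k(P)1_{W'}\rangle_{L^2(\nu)}\geq q_k(1)\nu(W)\nu(W')-1\geq1 .
\]
Expanding $q_k$, we find $s\leq k$ with $\langle1_W,P^s1_{W'}\rangle_{L^2(\nu)}\geq4^{-k}\geq e^{-3Km}$.
\end{proof}

By a \emph{family} we mean a collection $\calF$ of nonempty finite subsets of $B$ that is closed under passing to larger finite subsets of $B$. For $U,U'\subseteq S$ we put
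\[
\Pi_t(U,\calF,U')=\PP(x_0\in U,\ Y_t\in\calF,\ x_t\in U').
\]

\begin{definition}
Let $K\geq4$ be an integer. A family $\calF$ is \emph{$K$-large} if for all $U,U'\subseteq S$ of measure at least $1-1/K$ there is $0\leq t\leq Km$ with $\Pi_t(U,\calF,U')\geq e^{-Km}$.
\end{definition}

A $K$-large family is nonempty, and it is $K'$-large for all $K'\geq K$. Any family containing it is also $K$-large. The family of all nonempty finite subsets of $B$ is $4$-large, as one sees by taking $t=0$.

\begin{lemma}\label{lem:large}
Let $K\geq4$ be an integer.
\begin{enumerate}[(i)]
\item If a union of families $\calF_1\cup\cdots\cup\calF_k$ is $K$-large, then some $\calF_i$ is $kK$-large.
\item If $\calF$ and $\calF'$ are $K$-large, then $\calF\cap\calF'$ is $7K$-large.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose not, and for each $i$ choose sets $U_i,U_i'$ showing that $\calF_i$ is not $kK$-large. Then $U=\bigcap_iU_i$ and $U'=\bigcap_iU_i'$ have measure at least $1-1/K$. For every $t\leq Km$ we get
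\[
\Pi_t\Big(U,\bigcup_i\calF_i,U'\Big)<ke^{-kKm}\leq e^{-Km},
\]
contrary to the assumption.

(ii) Let $U,U'$ have measure at least $1-1/(7K)$. For $0\leq t\leq Km$ put
\begin{align*}
W_t&=\{y\in S:\Pi_t(U,\calF,\{y\})\geq e^{-Km}\nu(y)\},\\
W_t'&=\{y\in S:\Pi_t(\{y\},\calF',U')\geq e^{-Km}\nu(y)\},
\end{align*}
and let $W=\bigcup_tW_t$ and $W'=\bigcup_tW_t'$. We have $\Pi_t(U,\calF,S\setminus W)<e^{-Km}$ for all $t\leq Km$. As $\calF$ is $K$-large, this forces $\nu(W)\geq1/K$. In the same way $\nu(W')\geq1/K$.

By Lemma \ref{lem:chebyshev} there are $s\leq2Km$ and $t,t'\leq Km$ with
\[
\PP(x_0\in W_t,\,x_s\in W'_{t'})\geq\frac{e^{-3Km}}{(Km+1)^2}\geq e^{-5Km}.
\]
Split a path of length $t+s+t'$ into three parts of lengths $t$, $s$ and $t'$. If the image of the first part lies in $\calF$ and that of the third lies in $\calF'$, then the image of the whole path lies in $\calF\cap\calF'$. The Markov property gives
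\begin{align*}
\Pi_{t+s+t'}(U,\calF\cap\calF',U')
&\geq\sum_{y\in W_t}\sum_{y'\in W'_{t'}}\Pi_t(U,\calF,\{y\})\,P^s(y,y')\,\frac{\Pi_{t'}(\{y'\},\calF',U')}{\nu(y')}\\
&\geq e^{-2Km}\,\PP(x_0\in W_t,\,x_s\in W'_{t'})\geq e^{-7Km}.
\end{align*}
Since $t+s+t'\leq4Km$, this proves (ii).
\end{proof}

\subsection{A common splitting point}
The next theorem is related to the overlap theorem of \cite{FGLNP} for walks on an expander mapped to $\RR^d$. That result rests on Euclidean selection theorems, which we replace by Proposition \ref{prop:field}.

\begin{theorem}\label{thm:selection}
There is an integer $L$, depending only on the constant $n$ in \eqref{eq:constants}, for which the following holds. Under the assumptions of this section there is a point $p\in B$ with
\[
\PP\big(\Spl_R(Y_{Lm})\cap B(p,2)\neq\emptyset\big)\geq e^{-Lm}.
\]
\end{theorem}
\begin{proof}
Put $K_0=4$ and $K_i=(n+1)7^nK_{i-1}$, and let $L=K_n$. For $Z\subseteq X$ and $0\leq i\leq n$, let $\calF^i(Z)$ consist of the nonempty finite sets $Y\subseteq B$ for which $E_R^{\,i}(Y)$ meets $Z$. By Lemma \ref{lem:splitting}(i) this is a family, and it increases with $i$. Put $\calN_p=\calF^n(B(p,2))$.

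It suffices to find $p\in B$ for which $\calN_p$ is $L$-large. Indeed, taking $U=U'=S$ then gives $t\leq Lm$ with $\PP(Y_t\in\calN_p)\geq e^{-Lm}$, and $Y_t\subseteq Y_{Lm}$. So assume that no $\calN_p$ is $L$-large. We reach a contradiction in three steps.

\medskip
1) We choose a coloured net. Let $V\subseteq B$ be a maximal set whose points have mutual distances greater than $\eps$. It is finite, and every point of $B$ is within distance $\eps$ of it. Call distinct points $p,q\in V$ \emph{neighbours} if $d(p,q)\leq4\eps$. A ball of radius $1$ contains at most $n$ points of $V$, so every point has at most $n-1$ neighbours. We can therefore colour $V$ with the colours $1,\ldots,n$ so that neighbours get different colours. Let $V_p$ be the set of neighbours of $p$ whose colour is smaller than that of $p$.

\medskip
2) By induction on the colour $i$ of $p\in V$, we construct sets $Z_p\subseteq B\setminus B(p,2)$ with the following properties.
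\begin{enumerate}[(a)]
\item The set $\dir_p(Z_p)$ has diameter at most $\eps$.
\item The family $\calF^i(Z_p)$ is $K_i$-large.
\item For all $z\in Z_p$ and $q\in V_p$ there is $z'\in Z_q$ with $d(z,z')\leq d(p,z')+\eps$.
\end{enumerate}
Let $p$ have colour $i$, and suppose that the sets for the smaller colours have been constructed. Put
\[
\calG=\bigcap_{q\in V_p}\calF^{i-1}(Z_q),
\]
where an empty intersection means the family of all nonempty finite subsets of $B$. Each family in the intersection is $K_{i-1}$-large. By Lemma \ref{lem:large}(ii), the family $\calG$ is $7^nK_{i-1}$-large.

Let $Z$ be the set of all $z\in B$ such that for every $q\in V_p$ there is $z'\in Z_q$ with $d(z,z')\leq d(p,z')+\eps$. We claim that $\calG\subseteq\calF^i(Z)$. Given $Y\in\calG$, choose $z_q\in E_R^{\,i-1}(Y)\cap Z_q$ for each $q\in V_p$. These are fewer than $n$ points, each within distance $2R$ of $p$. By Lemma \ref{lem:splitting}(ii) there is $z\in E_R^{\,i}(Y)\subseteq B$ with $d(z,z_q)\leq d(p,z_q)+\eps$ for all $q\in V_p$. Thus $z\in Z$, which proves the claim.

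Cover $B(p,1)$ by $n$ sets of diameter at most $\eps$. Taking preimages under $\dir_p$, we write $Z\setminus B(p,2)$ as a union of sets $Z^{(1)},\ldots,Z^{(n)}$, each satisfying (a) and (c). Then
\[
\calG\subseteq\calN_p\cup\calF^i(Z^{(1)})\cup\cdots\cup\calF^i(Z^{(n)}).
\]
By Lemma \ref{lem:large}(i), one of these $n+1$ families is $K_i$-large. It is not $\calN_p$, since $K_i\leq L$. So it is some $\calF^i(Z^{(k)})$, and we put $Z_p=Z^{(k)}$.

\medskip
3) We obtain a field of directions. By (b) each $Z_p$ is nonempty. Choose $z_p\in Z_p$ and put $u_p=\dir_p(z_p)$, which lies in $B$ by convexity. Let $q\in V_p$, and let $z'\in Z_q$ be the point that (c) provides for $z_p$. Lemma \ref{lem:angle} and (a) give
\[
d(u_p,u_q)\leq d(\dir_p(z_p),\dir_q(z'))+d(\dir_q(z'),\dir_q(z_q))\leq\sqrt2+10\eps .
\]
Every pair of neighbours is of this form, so this contradicts Proposition \ref{prop:field}.
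\end{proof}

\section{Subexponential decay}\label{sec:decay}

In Section \ref{subsec:Tp} we combine Theorem \ref{thm:selection} with the count of splitting points to bound the norm of a weight on a ball. In Section \ref{subsec:powers} we apply this bound to the powers of one weight and prove Theorem \ref{thm:B}.

\subsection{The operators $T_p$}\label{subsec:Tp}
Let $a$ be a weight, let $R\geq1$, and let $t\geq1$ be an integer. For a path $\pi=(x_0,\ldots,x_t)\in\Gamma^{t+1}$ we put
\[
a(\pi)=\prod_{i=1}^ta(x_{i-1}^{-1}x_i),\qquad\Spl_R(\pi)=\Spl_R(\{x_0o,\ldots,x_to\}).
\]
The entry $A^t(x,y)=a^t(x^{-1}y)$ is the sum of $a(\pi)$ over all paths of length $t$ from $x$ to $y$. For $p\in X$, let $T_p(x,y)$ be the same sum restricted to the paths with $\Spl_R(\pi)\cap B(p,2)\neq\emptyset$. So $T_p$ is the part of $A^t$ that splits near $p$.

The following estimate is the analogue of the bound for one type of splitting in \cite{Haagerup,CKL,Borst}. A similar count underlies the centroid criteria for RD, see \cite{CR,Sapir}.

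\begin{lemma}\label{lem:HS}
The matrix $T_p$ is Hilbert--Schmidt, and
\[
\|T_p\|_{HS}\leq D(2)\big(3R(t+1)/\eps\big)^{\alpha}\,\|a^t\|_2 .
\]
\end{lemma}
\begin{proof}
Put $M=D(2)(3R(t+1)/\eps)^{\alpha}$ and fix $g\in\Gamma$. The paths from $x$ to $xg$ are the translates $x\pi$ of the paths $\pi$ from $e$ to $g$. We have $a(x\pi)=a(\pi)$ and $\Spl_R(x\pi)=x\Spl_R(\pi)$. By Lemma \ref{lem:splitting}(iii) and admissibility, for each $\pi$ there are at most $M$ elements $x$ such that $x\Spl_R(\pi)$ meets $B(p,2)$. Hence $\sum_xT_p(x,xg)\leq Ma^t(g)$. As the entries are nonnegative,
\[
\sum_{g}\sum_xT_p(x,xg)^2\leq\sum_g\Big(\sum_xT_p(x,xg)\Big)^2\leq M^2\|a^t\|_2^2 .\qedhere
\]
\end{proof}

Next we produce a spectral gap at a small cost in norm. Maximizing a ratio in order to find an expanding subgraph is a familiar device in extremal graph theory, see for instance \cite{KSz}. We combine it with the usual nodal domain argument.

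\begin{lemma}\label{lem:gap}
Let $a$ be a weight, let $S_0\subseteq\Gamma$ be finite with $\rho_a(S_0)>0$, and let $m\geq1$ be an integer. There are $S\subseteq S_0$ and a strictly positive unit vector $\xi\in\ell^2(S)$ such that:
\begin{enumerate}[(i)]
\item $\rho_a(S)\geq\rho_a(S_0)(\#S_0)^{-1/m^2}$;
\item $A_S\xi=\rho_a(S)\xi$, and all eigenvalues of $A_S$ on $\xi^{\perp}$ are at most $(1-\frac1{2m^2})\rho_a(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a nonempty set $S\subseteq S_0$ that maximizes $\rho_a(S)(\#S)^{-1/m^2}$. Then (i) holds. The matrix $A_S$ is irreducible, because otherwise a proper subset of $S$ would give the same norm. The Perron--Frobenius theorem provides $\xi$.

Let $\zeta\perp\xi$ be a real eigenvector with eigenvalue $\beta$. It takes both signs. After replacing $\zeta$ by $-\zeta$ if necessary, the nonempty set $S'=\{\zeta>0\}$ has at most $\#S/2$ elements. The restriction $\zeta'$ of $\zeta$ to $S'$ satisfies $A_{S'}\zeta'\geq\beta\zeta'$ pointwise, since the omitted terms are nonpositive. Together with the choice of $S$, this gives
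\[
\beta\leq\rho_a(S')\leq2^{-1/m^2}\rho_a(S)\leq\Big(1-\frac1{2m^2}\Big)\rho_a(S).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:key}
Let $L$ be as in Theorem \ref{thm:selection}. There is $C_1\geq1$ such that for every weight $a$, every $R\geq1$ and every integer $m\geq1$,
\[
\rho_a(\Gamma_R)^{Lm}\leq\exp\Big(C_1\Big(m+\frac Rm\Big)\Big)\,\|a^{Lm}\|_2 .
\]
\end{proposition}
\begin{proof}
We may assume that $\rho_a(\Gamma_R)>0$. Apply Lemma \ref{lem:gap} to $S_0=\Gamma_R$ and write $\rho=\rho_a(S)$. For $x,y\in S$ put
\[
P(x,y)=\frac{A(x,y)\xi(y)}{\rho\,\xi(x)},\qquad\nu(x)=\xi(x)^2,\qquad\iota(x)=xo .
\]
Then $P$ is stochastic and reversible with respect to $\nu$. Multiplication by $\xi$ is a unitary $L^2(\nu)\to\ell^2(S)$ that carries $P$ to $A_S/\rho$, so \eqref{eq:gap} holds.

Let $t=Lm$ and let $p$ be given by Theorem \ref{thm:selection}. The stationary chain follows a path $\pi=(x_0,\ldots,x_t)$ in $S$ with probability $\rho^{-t}\xi(x_0)a(\pi)\xi(x_t)$. Extending $\xi$ by zero and summing over the paths that split near $p$, we get
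\[
e^{-Lm}\leq\rho^{-t}\langle T_p\xi,\xi\rangle\leq\rho^{-t}\|T_p\|_{HS}.
\]
By Lemmas \ref{lem:gap}(i) and \ref{lem:growth} we have $\rho_a(\Gamma_R)^t\leq e^{LhR/m}\rho^t$. Lemma \ref{lem:HS} now yields
\[
\rho_a(\Gamma_R)^{Lm}\leq e^{LhR/m}\,e^{Lm}\,D(2)\big(3R(Lm+1)/\eps\big)^{\alpha}\,\|a^{Lm}\|_2 .
\]
The proposition follows, because $\log(Lm+1)\leq Lm$ and $\log R\leq2\sqrt R\leq m+R/m$.
\end{proof}

\subsection{The norms of convolution powers}\label{subsec:powers}

\begin{theorem}\label{thm:decay}
Suppose that $\Gamma$ acts admissibly on a complete CAT(0) space. There is a constant $C$ such that for all $r\geq2$ and all $f\in\CC\Gamma$ supported in $\Gamma_r$,
\[
\|\lambda(f)\|\leq\exp\Big(\frac{Cr}{\log r}\Big)\|f\|_2 .
\]
\end{theorem}
\begin{proof}
Since $\|\lambda(f)\|\leq(\#\Gamma_r)^{1/2}\|f\|_2$, we may assume that $r$ is an integer larger than a constant depending only on the action. For $f\neq0$, the weight $a(g)=|f(g)|+|f(g^{-1})|$ satisfies $\|\lambda(f)\|\leq\|\lambda(a)\|$ and $\|a\|_2\leq2\|f\|_2$. So it suffices to treat a weight $a$ supported in $\Gamma_r$, which we normalize by $\|\lambda(a)\|=1$. Put
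\[
\psi(j)=-\log\|a^j\|_2\quad(j\geq0),\qquad\delta_j=\psi(j)-\psi(j-1)\quad(j\geq1).
\]
We have to show that $\psi(1)\leq Cr/\log r$.

We have $\psi(0)=0$, and $\delta_j\geq0$ by the normalization. Moreover
\[
\|a^j\|_2^2=\langle a^{j-1},a^{j+1}\rangle\leq\|a^{j-1}\|_2\|a^{j+1}\|_2 .
\]
So $(\delta_j)$ is nonincreasing, and in particular $\delta_j\leq\psi(j)/j$. By \eqref{eq:limit} we have $\psi(j)/j\to0$. We now proceed in three steps.

\medskip
1) We show that for all integers $m,u,j\geq1$,
\begin{align}\label{eq:recursion}
\psi(Lmu)\leq Lmu\,\delta_j+C_1\Big(m+\frac{(j+u)r}{m}\Big).
\end{align}
Put $R=(j+u)r$. The operator $A^u$ maps $a^{j-1}$ to $a^{j-1+u}$, and both vectors are supported in $\Gamma_R$. Hence
\[
\rho_{a^u}(\Gamma_R)\geq\frac{\|a^{j-1+u}\|_2}{\|a^{j-1}\|_2}=e^{-(\delta_j+\cdots+\delta_{j+u-1})}\geq e^{-u\delta_j}.
\]
Proposition \ref{prop:key}, applied to the weight $a^u$, gives \eqref{eq:recursion}.

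\medskip
2) We show that, with $C_2=12C_1L$,
\begin{align}\label{eq:apriori}
\psi(Lr)\leq C_2r .
\end{align}
For $i\geq0$ put $j_i=4^iLr$. We use \eqref{eq:recursion} with $m=2^ir$, $u=2^i$ and $j=j_{i+1}$. Then $Lmu=j_i$ and $(j+u)r/m\leq5Lur=5Lm$. Dividing by $j_i$, we obtain
\[
\frac{\psi(j_i)}{j_i}\leq\delta_{j_{i+1}}+\frac{6C_1}{2^i}\leq\frac{\psi(j_{i+1})}{j_{i+1}}+\frac{6C_1}{2^i}.
\]
As $\psi(j_i)/j_i\to0$, summation over $i$ gives $\psi(j_0)/j_0\leq12C_1$. This is \eqref{eq:apriori}.

\medskip
3) We bound $\psi(1)$. We may assume that $\psi(1)\geq r^{4/5}$, as otherwise there is nothing to prove. Let $2\leq j\leq\sqrt r$. By \eqref{eq:apriori} we have $r^{4/5}\leq\psi(j)\leq C_2r$. So the integer $m=\lceil C_2jr/\psi(j)\rceil$ satisfies
\[
j\leq m\leq\frac{2C_2jr}{\psi(j)}\leq2C_2r^{7/10}.
\]
It follows that
\[
\frac{C_1(j+1)r}{m}\leq\frac{2C_1}{C_2}\psi(j)\leq\frac{\psi(j)}3,\qquad
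C_1m\leq\frac{r^{4/5}}3\leq\frac{\psi(j)}3,
\]
the latter because $r$ is large. Since $\psi(j)\leq\psi(Lm)$, inequality \eqref{eq:recursion} with $u=1$ gives
\[
\frac{\psi(j)}3\leq Lm\,\delta_j\leq\frac{2LC_2jr}{\psi(j)}\,\delta_j .
\]
Consequently
\[
\frac1{\psi(j-1)}-\frac1{\psi(j)}\geq\frac{\delta_j}{\psi(j)^2}\geq\frac1{6LC_2r}\cdot\frac1j .
\]
For $r\geq64$ we have $\sum_{2\leq j\leq\sqrt r}1/j\geq\log(\sqrt r/2)\geq\frac13\log r$. Summing over $j$, we conclude that $1/\psi(1)\geq\log r/(18LC_2r)$, as required.
\end{proof}

Theorem \ref{thm:B} follows, because for a finitely generated group there is $c\geq1$ such that the word ball of radius $r$ is contained in $\Gamma_{cr}$.

\section{The assembly map is an isomorphism for CAT(0) groups}\label{sec:BC}

We now deduce Theorem \ref{thm:A}. The first lemma verifies the hypotheses of Theorem \ref{thm:lafforgue}. It is well known for cocompact actions, and we include the proof to cover all admissible ones.

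\begin{lemma}\label{lem:net}
There is a $\Gamma$-invariant subset $X_0\subseteq X$ that is uniformly locally finite, weakly geodesic and strongly bolic for the induced metric. The action of $\Gamma$ on it is proper.
\end{lemma}
\begin{proof}
Choose a maximal set $V_0\subseteq X$ such that $d(gv,v')>1$ for all $g\in\Gamma$ and all distinct $v,v'\in V_0$. Put $X_0=\Gamma V_0$. A set of diameter at most $1$ meets at most one orbit in $X_0$, and it does so in at most $D(1)$ points. Hence a ball of radius $r$ contains at most $N(r,1)D(1)$ points of $X_0$. The action is proper by Definition \ref{def:admissible}(2).

By maximality, every point of $X$ is within distance $1$ of $X_0$. Conditions (B1) and (B2) hold in $X$ with $\kappa=0$, so they hold in $X_0$ with $\kappa=1$. For (B3) we use the CAT(0) quadrilateral inequality
\[
d(x,y')^2+d(x',y)^2\leq d(x,y)^2+d(x',y')^2+d(x,x')^2+d(y,y')^2 .
\]
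Suppose that $d(x,x')+d(y,y')\leq r$ and put $\Sigma=d(x,y)+d(x',y')$. Since $|d(x,y)-d(x',y')|\leq r$, the inequality gives $(d(x,y')+d(x',y))^2\leq\Sigma^2+3r^2$. Thus $d(x,y')+d(x',y)\leq\Sigma+3r^2/(2\Sigma)$, which proves (B3).
\end{proof}

The second lemma goes back to Lafforgue \cite[Section 1.7]{Lafforgue} and Nica \cite{Nica}. Its point for us is that spectral radii need only be compared on a dense subalgebra. We recall the proof.

\begin{lemma}\label{lem:spectral}
Let $\theta:\calA\to\calB$ be a continuous unital homomorphism of Banach algebras. Let $\calD\subseteq\calA$ be a dense unital subalgebra such that $\theta(\calD)$ is dense in $\calB$. Suppose that $x$ and $\theta(x)$ have the same spectral radius for all $k\geq1$ and $x\in M_k(\calD)$. Then $\theta_*:K_*(\calA)\to K_*(\calB)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $x\in M_k(\calD)$ and suppose that $\theta(x)$ is invertible. By density there is $y\in M_k(\calD)$ such that $\theta(1-xy)$ and $\theta(1-yx)$ have norm less than $1$. Then $1-xy$ and $1-yx$ have spectral radius less than $1$, so $x$ is invertible in $M_k(\calA)$. Hence $\theta$ preserves the spectrum of every element of $M_k(\calD)$.

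For a closed set $F\subseteq\CC$, let $\Omega_k(\calA)$ be the open set of matrices in $M_k(\calA)$ whose spectrum avoids $F$, and define $\Omega_k(\calB)$ likewise. Every component of $\Omega_k(\calA)$ meets $M_k(\calD)$, and every component of $\Omega_k(\calB)$ meets $\theta(M_k(\calD))$. Two points of $\theta(M_k(\calD))$ in one component of $\Omega_k(\calB)$ are joined inside it by a polygonal path with vertices in $\theta(M_k(\calD))$. By the first paragraph, any lifts of the vertices to $M_k(\calD)$ span a polygonal path in $\Omega_k(\calA)$. So $\theta$ induces a bijection $\pi_0\Omega_k(\calA)\to\pi_0\Omega_k(\calB)$.

For $F=\{0\}$ these sets are the homotopy classes of invertible matrices. For $F=\{z:\operatorname{Re}z=1/2\}$, holomorphic functional calculus identifies them with the homotopy classes of idempotent matrices. Passing to the limit over $k$ gives the statement for $K_1$ and for $K_0$.
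\end{proof}

\begin{theorem}\label{thm:BC}
Suppose that $\Gamma$ acts admissibly on a complete CAT(0) space. Then $\mu_r:K_*^{\Gamma}(\underline{E}\Gamma)\to K_*(C_r^*(\Gamma))$ is an isomorphism.
\end{theorem}
\begin{proof}
Following \cite{Lafforgue}, let $\calA(\Gamma)$ be the completion of $\CC\Gamma$ in the norm $\|f\|_{\calA}=\|\lambda(|f|)\|$. This norm is unconditional, and it is submultiplicative because $|f*f'|\leq|f|*|f'|$. It dominates the reduced norm, so we get a contraction $\theta:\calA(\Gamma)\to C_r^*(\Gamma)$. By Lemma \ref{lem:net} and Theorem \ref{thm:lafforgue}, the map $\mu_{\calA}$ is an isomorphism. As $\mu_r=\theta_*\circ\mu_{\calA}$, it remains to check the hypothesis of Lemma \ref{lem:spectral} for $\calD=\CC\Gamma$.

We norm $M_k(\calA(\Gamma))$ by the sum of the norms of the entries. Let $x\in M_k(\CC\Gamma)$ have all its entries supported in $\Gamma_r$, where $r\geq2$. Each entry $f$ of $x^j$ is supported in $\Gamma_{jr}$ and satisfies $\|f\|_2\leq\|\theta(x)^j\|$. Theorem \ref{thm:decay}, applied to $|f|$, gives
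\[
\|\theta(x)^j\|\leq\|x^j\|_{M_k(\calA(\Gamma))}\leq k^2\exp\Big(\frac{Cjr}{\log(jr)}\Big)\|\theta(x)^j\| .
\]
Taking $j$-th roots and letting $j\to\infty$, we see that $x$ and $\theta(x)$ have the same spectral radius.
\end{proof}

For a torsion-free group, surjectivity of $\mu_r$ implies that the canonical trace takes integer values on $K_0(C_r^*(\Gamma))$, and hence that $C_r^*(\Gamma)$ has no idempotents other than $0$ and $1$, see \cite[Section 6.3]{Valette}. Theorem \ref{thm:A} is therefore the first case of the following corollary.

\begin{corollary}\label{cor:examples}
Let $\Gamma$ be a subgroup of one of the following groups:
\begin{enumerate}
\item a CAT(0) group;
\item the fundamental group of a complete Riemannian manifold with bounded nonpositive sectional curvature and positive injectivity radius;
\item a discrete group acting properly and cocompactly on the Davis realization of a locally finite building of any Coxeter type of finite rank.
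\end{enumerate}
Then $\Gamma$ satisfies the Baum--Connes conjecture. If $\Gamma$ is torsion-free, then $C_r^*(\Gamma)$ has no nontrivial idempotents.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:BC} it suffices to give an admissible action of the ambient group. In case (1) this was noted after Definition \ref{def:admissible}. Case (3) is contained in case (1) by \cite{Davis}. In case (2) we use the action on the universal cover. The first condition of Definition \ref{def:admissible} follows from the Bishop--Gromov inequality. The second then holds because every nontrivial element moves every point by at least twice the injectivity radius.
\end{proof}

\end{document}
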